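\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\oD}{\overline{\mathcal{D}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\wG}{\widetilde{G}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

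\begin{document}
\title[Asymptotic stability of finite-gap waves for KP-II]
{Asymptotic stability of periodic and quasi-periodic waves for the KP-II equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{KP-II, cnoidal wave, finite-gap solution, asymptotic stability, phase shift}
\subjclass[2020]{Primary 35B35, 37K40; Secondary 35Q53, 37K15}
\begin{abstract}
We prove that every real regular finite-gap solution of the KP-II equation on
$\R^2$ is asymptotically stable under localized perturbations of arbitrary size.
This class contains all cnoidal waves, the doubly periodic waves of genus two,
and quasi-periodic waves with any number of phases. If the initial perturbation
belongs to $W^{7,1}(\R^2)$, then the solution is global and converges to the
unperturbed wave, uniformly in space and at an algebraic rate. Unlike a line
soliton, the wave retains no phase shift.
\end{abstract}
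\maketitle
\tableofcontents

\section{Introduction}
The KP-II equation
\begin{equation}\label{KP}
\pd_x\bigl(\pd_tu+\pd_x^3u+3\pd_x(u^2)\bigr)+3\pd_y^2u=0,\qquad (t,x,y)\in\R^3,
\end{equation}
governs long waves in shallow water whose crests are nearly parallel to the
$y$-axis. It was introduced in \cite{KP} to decide whether such waves withstand
disturbances that vary along the crest. The Cauchy problem is globally well posed
in $L^2(\R^2)$ \cite{Bo}, also on the background of a line soliton \cite{MST}.
For the long time behavior of solutions that decay at infinity, see
\cite{HHK,Chen}.

For the line soliton $c\sech^2(\sqrt{c/2}\,(x-2ct))$, the stability question was
answered by Mizumachi \cite{Miz15,Miz18}. After a small localized perturbation
the solution stays close to a soliton whose amplitude and position depend on
$(t,y)$. The perturbation leaves a permanent trace on the position.

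\begin{theorem}[{\cite[Theorem~1.5 and the proof of Corollary~1.6]{Miz19}}]\label{thm:miz}
Suppose that the initial perturbation $v_0$ of a line soliton is such that
$\la x\ra(\la x\ra+\la y\ra)v_0$ is small in $H^1(\R^2)$, and let $x(t,y)$ be the
position of the crest. Then $x(t,y)-2ct$ is bounded. There is a constant $h$ such
that, for each $\eps>0$, this function tends as $t\to\infty$ to $h$ uniformly in
$|y|\le(\sqrt{8c}-\eps)t$ and to $0$ uniformly in $|y|\ge(\sqrt{8c}+\eps)t$.
There are arbitrarily small $v_0$ for which $h\ne0$.
\end{theorem}

See \cite{Po} for an approach by the B\"acklund transform, and \cite{Wu,Miz26} for
work on multi-line solitons.

The other basic coherent structures of \eqref{KP} are the finite-gap solutions
\begin{equation}\label{theta}
q(t,x,y)=2\pd_x^2\log\theta(Ux+Vy+Wt+z_0)+c
\end{equation}
of Krichever \cite{Kr77}, where $\theta$ is the theta function of a compact
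Riemann surface of genus $g\ge1$. The real regular ones were classified in
\cite{DN}, and we recall them in Section~\ref{sec:fg}. For $g=1$ they are the
cnoidal waves. For $g=2$ they include the hexagonal patterns observed in wave
tanks \cite{HSS}. In general they are quasi-periodic with $g$ phases.

Less is known about the stability of these waves. The transverse spectral and
linear stability of cnoidal waves was studied in \cite{KSF,Har,HLP}, and the
nonlinear problem is pointed out as open in \cite{Har}. For the KdV equation on
the line, Bukieda and de Rijk \cite{BdR} recently proved that cnoidal waves are
stable under small localized perturbations up to a phase modulation. In one
dimension a modulation cannot be avoided: a perturbed finite-gap solution
approaches a wave whose phases depend on $x/t$ \cite{MLT}.

We show that in the plane all the waves \eqref{theta} are asymptotically stable,
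with no modulation and no restriction on the size of the perturbation.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ with the following property. Let $q$ be
a real regular finite-gap solution of \eqref{KP}, and let $M>0$. Then there is a
constant $C$ such that for every real $v_0$ with $\|v_0\|_{W^{7,1}(\R^2)}\le M$,
equation \eqref{KP} has a unique solution $u=q+v$ with $v\in C(\R;H^3(\R^2))$ and
$v(0)=v_0$, and for all $t\in\R$,
\begin{align}
\|u(t)-q(t)\|_{W^{1,\infty}(\R^2)}&\le C\la t\ra^{-\delta}\|v_0\|_{W^{7,1}(\R^2)},\label{main1}\\
\|u(t)-q(t)\|_{W^{1,4}(\R^2)}&\le C\|v_0\|_{W^{7,1}(\R^2)}.\label{main2}
\end{align}
\end{theorem}

\begin{remark}
Solutions are understood in the sense of the integral equation \eqref{duhamel}.
We impose no weights on $v_0$, no condition on $\int v_0\,dx$, and no Diophantine
condition on the frequencies of $q$. Global existence is part of the assertion,
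since the backgrounds in \cite{MST} decay in one direction.
\end{remark}

\begin{remark}
By \eqref{main1}, the counterpart of the constant $h$ in Theorem~\ref{thm:miz} is
always zero. Theorem~\ref{thm:miz} also shows that \eqref{main1} is false for line
solitons, which are limits of cnoidal waves. Our constant $C$ depends on the
Riemann surface. The proof gives $\delta=1/185$, and we have not tried to
optimize this exponent or the number of derivatives.
\end{remark}

We know of no earlier asymptotic stability result for a nonconstant periodic
solution of \eqref{KP}. Nor do we know of a nonlinear stability result under
localized perturbations for the two-dimensional waves of genus $g\ge2$.

The proof represents $u$ by a $\db$-problem on one half $\cD$ of the Riemann
surface of $q$. For $q=0$ this method is due to Ablowitz, Bar Yaacov and Fokas
\cite{ABF}, and Wickerhauser \cite{Wi} justified it for small data. As in the work
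of Grinevich and Novikov \cite{GN}, Vekua's similarity principle solves the
inverse problem without smallness. The contour integrals of Baker--Akhiezer
functions in Section~\ref{sec:green} and the counting of zeros of real
differentials follow ideas of Krichever \cite{Kr89}.

For large data the main difficulty is the direct problem, because the integral
equation for the Jost solutions could fail to be solvable at some points of
$\oD$. Grinevich \cite{Gr} excluded this for $q=0$ and exponentially decaying
potentials. We exclude it by a maximum principle. The regularized diagonal of the
perturbed Green function, as a function of the spectral parameter, has no
critical point in $\cD$ and no extremum on the inner boundary curves. It is
therefore controlled by its values for large spectral parameter, and this bounds
a Fredholm determinant from below (Proposition~\ref{prop:noexc}).

Section~\ref{sec:inverse} treats the inverse problem, and
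Sections~\ref{sec:green} and \ref{sec:direct} treat the direct problem. The decay
estimate is proved in Section~\ref{sec:decay}. In Section~\ref{sec:proof} we
identify the resulting function with the solution of the Cauchy problem.

We close with some notation. We write $X=(x,y)$ and $\la a\ra=(1+|a|^2)^{1/2}$. The
spectral parameter is $\lambda=\alpha+i\beta$ or $\mu$, the area measure is $dA$,
and $\db=\pd/\pd\bar\lambda$. The constants implied by $\lesssim$ and $\simeq$ may
depend on the Riemann surface and on the order of any derivatives involved.

\section{Preliminaries}
\subsection{Finite-gap solutions}\label{sec:fg}
Let $D_1,\dots,D_g$ be disjoint closed discs in the open upper half plane, with
centers $c_j$, radii $r_j$ and boundaries $C_j$. Put
$$\cD=\{\im\lambda>0\}\setminus(D_1\cup\dots\cup D_g),\qquad
\tau(\lambda)=i(\lambda-c_j)/r_j\quad\text{for $\lambda\in C_j$.}$$
Let $F$ be the Riemann sphere with the interiors of the $D_j$ and of their mirror
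images removed. Identifying $\lambda\in C_j$ with $\bar\lambda$, we obtain from $F$
a compact Riemann surface $\Gamma$ of genus $g$.

For $\vt\in\R^g$, the functions on $F$ satisfying
$f(\bar\lambda)=e^{2i\vt_j}\tau(\lambda)f(\lambda)$ for $\lambda\in C_j$ are the
sections of a line bundle on $\Gamma$. Its degree is $g$, by the argument
principle. The involution $f\mapsto\overline{f(\bar\lambda)}$ acts on sections. The
sections that it fixes correspond to the functions on $\oD$ such that
\begin{equation}\label{BC}
\bar f=f\ \text{ on $\R$},\qquad \bar f=e^{2i\vt_j}\tau f\ \text{ on $C_j$}\quad(1\le j\le g).
\end{equation}
We refer to this condition as $\mathrm{BC}(\vt)$.

If \eqref{BC} holds, then $e^{i\vt_j}\tau^{1/2}f$ is real on $C_j$ and changes sign
after one turn. So $f$ vanishes somewhere on each $C_j$. If $f$ is a nonzero
holomorphic section, these are all of its $g$ zeros. Splitting an arbitrary
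section as $f_1+if_2$ with $f_1,f_2$ fixed by the involution, we see that
\begin{equation}\label{nosection}
\text{a holomorphic section that vanishes at $\infty$ is identically zero.}
\end{equation}
By the Riemann--Roch theorem there is thus a unique holomorphic section
$m_0(\lambda;\vt)$ with $m_0(\infty;\vt)=1$. It satisfies \eqref{BC}, has one simple
zero on each $C_j$, and has no other zeros.

Likewise, for $\mu\in\cD$ there is a unique meromorphic section
$\cK(\cdot,\mu;\vt)$ which vanishes at $\infty$ and whose only pole is a simple one
at $\mu$ with residue $1$. This is the Szeg\H{o} kernel. By its expression through
theta functions and the prime form \cite[Chapters II and VI]{Fay}, it is
meromorphic on $\Gamma\times\Gamma$ as a half-differential in each variable, with
only a simple pole on the diagonal. Both $\cK$ and $m_0$ are smooth and
$\pi$-periodic in $\vt$. Hence for $\lambda,\mu\in\oD$ and every multi-index
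$\kappa$,
\begin{equation}\label{szego}
|\pd_\vt^\kappa\cK(\lambda,\mu;\vt)|+|\pd_\vt^\kappa\cK(\bar\lambda,\mu;\vt)|
\lesssim|\lambda-\mu|^{-1},\qquad
|\pd_\vt^\kappa(m_0(\lambda;\vt)-1)|\lesssim\la\lambda\ra^{-1}.
\end{equation}

Let $p_1,p_2,p_3$ be the holomorphic functions in $\cD$ which are real on $\R$,
have constant imaginary part on each $C_j$, and satisfy
\begin{equation}\label{pn}
p_1=\lambda+O(\lambda^{-1}),\quad p_2=\lambda^2+O(\lambda^{-1}),\quad
p_3=-4\lambda^3+O(\lambda^{-1})\qquad(\lambda\to\infty).
\end{equation}
Each $dp_n$ extends to a meromorphic differential on $\Gamma$ with a single pole,
of order $n+1$. Fix $Z\in\R^g$ and put
$$\Phi(t,X;\lambda)=xp_1+yp_2+tp_3,\qquad \vt_j(t,X)=Z_j+\im\Phi|_{C_j}.$$
A function $m$ satisfies $\mathrm{BC}(\vt(t,X))$ if and only if $e^\Phi m$ satisfies
$\mathrm{BC}(Z)$. The Baker--Akhiezer function is
$\Psi_0=e^\Phi m_0(\lambda;\vt(t,X))$. Expanding it at $\infty$, we define $q$ by
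$$\Psi_0=e^{\lambda x+\lambda^2y-4\lambda^3t}
\bigl(1+\xi_0\lambda^{-1}+O(\lambda^{-2})\bigr),\qquad q=-2\pd_x\xi_0 .$$
Then $q$ is real, and it is bounded together with all its derivatives. It has the
form \eqref{theta} and solves \eqref{KP}; the latter is reproved in
Proposition~\ref{prop:inverse}.

By \cite{DN} and the Schottky uniformization \cite[Chapter~5]{BBEIM}, all real
regular finite-gap solutions associated with smooth curves are obtained in this
way, up to the symmetry $u\mapsto u(t,x-6ct,y)+c$. Theorem~\ref{thm:main} is
invariant under this symmetry, so we fix $q$ as above from now on.

\subsection{The Abelian integrals}
Put
$$k(\lambda)=2(\im p_1,\im p_2),\qquad J(\lambda)=4\im(\overline{p_1'}\,p_2').$$
Then $2\im\Phi=k\cdot X+2t\im p_3$, and $|J|$ is the Jacobian of $k$. Since the
expansions \eqref{pn} have real coefficients,
\begin{equation}\label{ksize}
\la k\ra\simeq1+\beta\la\alpha\ra,\qquad
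|\im p_1|\la\lambda\ra\lesssim\la k\ra^2,\qquad
|\im p_3|\lesssim\la\lambda\ra\la k\ra^2 .
\end{equation}
The function $p_1$ is the classical conformal map of $\cD$ onto the upper half
plane with $g$ horizontal slits. Let $E=p_2\circ p_1^{-1}$. We also note that
\begin{equation}\label{twozeros}
\text{a real linear combination of $dp_1,dp_2,dp_3$ has at least two distinct zeros on each $C_j$.}
\end{equation}
Indeed, it vanishes where the real part of its primitive is extremal on $C_j$.

\begin{lemma}\label{lem:geom}
The zeros of $p_1'$ in $\oD$ are simple and lie on the circles $C_j$. We have
$J\simeq\dist(\lambda,\pd\cD)$, and $k$ is injective on $\cD$. Moreover, $\re E$
decreases upward along every vertical ray of the slit domain, including across
the slits.
\end{lemma}
\begin{proof}
Let $\omega=a_1dp_1+a_2dp_2\ne0$ with $a_1,a_2\in\R$. If $a_2=0$, then $\omega$ has
$2g$ zeros on $\Gamma$. If $a_2\ne0$, it has $2g+1$ zeros, and one of them is real
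because $a_1p_1+a_2p_2$ has an extremum on $\R$. By \eqref{twozeros}, in both cases
all zeros are simple and lie on $\pd\cD$.

It follows that $J\neq0$ in $\cD$. Near $\infty$ we have
$J=8\beta(1+O(|\lambda|^{-2}))$, so $J>0$. In a holomorphic coordinate that
straightens the boundary, $p_1'$ and $p_2'$ are real on the boundary. There $J$
vanishes, and its normal derivative is a nonzero multiple of $p_1'p_2''-p_1''p_2'$.
This Wronskian does not vanish, since no $\omega$ has a double zero. Thus
$J\simeq\dist(\lambda,\pd\cD)$.

Now $J>0$ means that $\im E'>0$. So $\im E$ increases strictly along horizontal
lines, except along the slits, where it is constant. This shows that $k$ is
injective. Also $\re E$ decreases along vertical lines between the slits. On a
slit $E'$ is real. By $\im E'>0$ and the Cauchy--Riemann equations, $\re E$ is
convex on the upper side and concave on the lower side. The two functions agree
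at the end points, so the jump of $\re E$ from the lower to the upper side is not
positive.
\end{proof}

Let $d\nu=\la k\ra^{-3}J\,dA$. This is a finite measure on $\cD$, because $k$ is
injective.

\begin{lemma}\label{lem:integral}
Uniformly in $\lambda\in\oD$,
\begin{equation}\label{int1}
\int_\cD\la k(\mu)\ra^{-3}J(\mu)^{-1/3}|\lambda-\mu|^{-4/3}\,dA(\mu)\lesssim1,
\end{equation}
and consequently
\begin{equation}\label{int2}
\int_\cD\frac{|f(\mu)|}{\la k(\mu)\ra^3|\lambda-\mu|}\,dA(\mu)\lesssim\|f\|_{L^4(\nu)} .
\end{equation}
\end{lemma}
\begin{proof}
Write $\mu=\alpha'+i\beta'$ and use
$|\lambda-\mu|^{-4/3}\le|\alpha-\alpha'|^{-7/8}|\beta-\beta'|^{-11/24}$. Away from
the circles we have $J\simeq\beta'$. By \eqref{ksize} and scaling,
$$\int_0^\infty(1+\beta'\la\alpha'\ra)^{-3}(\beta')^{-1/3}|\beta-\beta'|^{-11/24}\,d\beta'
\lesssim\la\alpha'\ra^{-5/24}.$$
The remaining integral in $\alpha'$ is bounded because $\frac5{24}+\frac78>1$. Near
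a circle the same splitting applies in polar coordinates. This proves
\eqref{int1}, and \eqref{int2} follows from H\"older's inequality.
\end{proof}

\subsection{The local Cauchy problem}
Let $\mL=-\pd_x^3-3\pd_x^{-1}\pd_y^2$, which is skew-adjoint on every $H^n(\R^2)$.
We say that $u=q+v$ solves \eqref{KP} if
\begin{equation}\label{duhamel}
v(t)=e^{t\mL}v_0-3\int_0^te^{(t-s)\mL}\pd_x(2qv+v^2)(s)\,ds .
\end{equation}
Integration by parts and the usual commutator estimates give, for solutions $v$,
$\tilde v$ and $n\ge3$,
\begin{align}
\Bigl|\frac d{dt}\|v\|_{H^n}^2\Bigr|&\lesssim(1+\|\nabla v\|_{L^\infty})\|v\|_{H^n}^2,\label{en1}\\
\Bigl|\frac d{dt}\|v-\tilde v\|_{L^2}^2\Bigr|&\lesssim
(1+\|\nabla v\|_{L^\infty}+\|\nabla\tilde v\|_{L^\infty})\|v-\tilde v\|_{L^2}^2 .\label{en2}
\end{align}
The classical energy method (see \cite{IN} for $q=0$) therefore applies. Solutions
in $C(I;H^3)$ are unique. For $v_0\in H^\infty$ there is a local solution in
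$C(I;H^\infty)$, and it can be continued as long as $\|\nabla v\|_{L^\infty}$ stays
bounded.

\section{The inverse problem}\label{sec:inverse}
In this section we construct solutions of \eqref{KP} from functions on $\cD$. Let
$\cC$ be the real Banach space of continuous complex functions on
$\oD\cup\{\infty\}$. For measurable $b$ on $\cD$, put
$\|b\|_n=\sup_\cD\la k\ra^n|b|$. We begin with a form of the similarity principle
\cite{Ve}.

\begin{lemma}\label{lem:sim}
Let $\|b\|_3<\infty$. Suppose that $f\in\cC$ satisfies $\db f=b\bar f$ in $\cD$ and
$\mathrm{BC}(\vt)$. Then $f=f(\infty)e^\sigma m_0(\cdot;\vt')$ for some $\sigma\in\cC$
and $\vt'\in\R^g$. In particular, $f=0$ if $f(\infty)=0$.
\end{lemma}
\begin{proof}
Let $b_1=b\bar f/f$ where $f\ne0$, and let $b_1=0$ elsewhere in the upper half
plane. Extend it by $b_1(\bar\lambda)=\overline{b_1(\lambda)}$. The Cauchy transform
$\sigma_1=\frac1{\pi\lambda}*b_1$ is locally H\"older continuous and real on $\R$.
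It tends to $0$ at $\infty$, because by \eqref{int2} the contribution of $|\mu|>R$
is $O(\nu(|\mu|>R)^{1/4})$ uniformly in $\lambda$.

The modified Dirichlet problem provides a holomorphic $\sigma_2\in\cC$, real on
$\R$ and zero at $\infty$, such that $\sigma=\sigma_1-\sigma_2$ has constant
imaginary part on each $C_j$. Then $e^{-\sigma}f$ is holomorphic and satisfies
$\mathrm{BC}(\vt')$ with $\vt_j'=\vt_j+\im\sigma|_{C_j}$. By \eqref{nosection} it
equals $f(\infty)m_0(\cdot;\vt')$.
\end{proof}

Given $b$ and $\vt$, define a real-linear operator $T$ by
\begin{equation}\label{defT}
Tf(\lambda)=h(\lambda)+\overline{h(\bar\lambda)},\qquad
h(\lambda)=\frac1\pi\int_\cD\cK(\lambda,\mu;\vt)b(\mu)\overline{f(\mu)}\,dA(\mu).
\end{equation}
By \eqref{szego} and \eqref{int2},
\begin{equation}\label{Tbound}
\sup_{\oD}|Tf|\lesssim\|\la k\ra^3bf\|_{L^4(\nu)} .
\end{equation}
The same bound holds if $\cK$ is replaced by $\pd_\vt^\kappa\cK$.

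\begin{lemma}\label{lem:T}
Let $\|b\|_3\le M$. Then $I-T$ is invertible on $\cC$. The function
$m=(I-T)^{-1}m_0$ is the unique element of $\cC$ such that
\begin{equation}\label{dbar}
\db m=b\bar m,\qquad m\text{ satisfies }\mathrm{BC}(\vt),\qquad m(\infty)=1 .
\end{equation}
There is a constant $C(M)$ such that $\|(I-T)^{-1}\|\le C(M)$ and $m(0)\ge1/C(M)$.
\end{lemma}
\begin{proof}
By \eqref{Tbound}, the part $|\mu|>R$ of the integral \eqref{defT} is uniformly
small for large $R$. On $|\mu|\le R$, the kernels $\cK(\lambda,\cdot\,;\vt)$ and
$\cK(\bar\lambda,\cdot\,;\vt)$ are continuous $L^1$-valued functions of
$(\lambda,\vt)$, including at $\lambda=\infty$, where they vanish. Hence the set
$$\{Tf:\ \|f\|_\cC\le1,\ \|b\|_3\le M,\ \vt\in\R^g\}$$
is relatively compact in $\cC$. Moreover $\db Tf=b\bar f$, the function $Tf$
satisfies $\mathrm{BC}(\vt)$, and $Tf(\infty)=0$. Lemma~\ref{lem:sim} and the
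Fredholm alternative give the first two assertions.

The set of pairs $(\la k\ra^3b,\ \vt\bmod\pi)$ with $\|b\|_3\le M$ is compact and
metrizable for the weak-$*$ topology of $L^\infty$. If a sequence of pairs
converges and $f_n\to f$ in $\cC$, then $T_nf_n\to Tf$ pointwise, and hence in
$\cC$ by relative compactness. If the inverses were unbounded, we could find a
convergent sequence of pairs and unit vectors $f_n$ with $f_n-T_nf_n\to0$. A
subsequence of $f_n$ would converge to a nonzero solution of $f=Tf$, which is
impossible.

The same reasoning shows that $m$ depends continuously on the pair. By
Lemma~\ref{lem:sim}, $m$ has no real zeros, so $m(0)>0$. The lower bound follows
by compactness.
\end{proof}

We call a function $S$ on $\cD$ \emph{rapidly decreasing} if
$\|S\|_n+\|(\im p_3)S\|_n<\infty$ for all $n$. For such $S$, let $T=T(t,X)$ and
$m=m(t,X;\lambda)$ correspond to
$$b=Se^{-2i\im\Phi(t,X;\lambda)},\qquad \vt=\vt(t,X).$$
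Then $\Psi=e^\Phi m$ satisfies $\db\Psi=S\bar\Psi$ and $\mathrm{BC}(Z)$. Neither
condition involves $(t,X)$. We define real functions $u_S$ and $w_S$ by
\begin{equation}\label{defu}
u_S=\frac{\Psi_y-\Psi_{xx}}\Psi\Big|_{\lambda=0},\qquad
w_S=-\frac{\Psi_t+4\Psi_{xxx}+6u_S\Psi_x}{3\Psi}\Big|_{\lambda=0}-\pd_xu_S ,
\end{equation}
and we write $w_q$ for the function $w_S$ with $S=0$.

\begin{proposition}\label{prop:inverse}
Let $S$ be rapidly decreasing. Then $u_S$, $\pd_tu_S$, $w_S$ and all their
$X$-derivatives are bounded and continuous on $\R^3$, and $(u,w)=(u_S,w_S)$ solves
\begin{equation}\label{system}
u_t+u_{xxx}+6uu_x+3w_y=0,\qquad w_x=u_y .
\end{equation}
For $S=0$ we have $u_S=q$. In general $w_S-w_q\in L^\infty(\R;L^4(\R^2))$. If
$\|S\|_6\le M$, then
\begin{align}
\|u_S(t)-q(t)\|_{W^{1,4}}&\le C(M)\|S\|_6,\label{inv4}\\
\|u_S(t)-q(t)\|_{W^{1,\infty}}&\le C(M)\max_{|\gamma|\le3}\ \sup_{X,\lambda}
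|\pd_X^\gamma(Tm_0)(t,X;\lambda)| .\label{invinf}
\end{align}
\end{proposition}
\begin{proof}
Below, $D$ denotes a derivative of the form $\pd_X^\gamma$ or $\pd_t\pd_X^\gamma$.
We have $\pd_X^\gamma b=(-ik)^\gamma b$ and $\pd_tb=-2i(\im p_3)b$, and $\vt(t,X)$
is affine. By \eqref{Tbound} and dominated convergence, $DT$ exists in the
operator norm, is continuous in $(t,X)$, and satisfies
\begin{equation}\label{DT}
\|(DT)f\|_\cC\le C\|f\|_{L^4(\nu)} .
\end{equation}
For $D=\pd_X^\gamma$ we have $C\lesssim\|S\|_{|\gamma|+3}$. Together with
Lemma~\ref{lem:T}, this gives the stated regularity.

Suppose first that $S$ has bounded support. Then $m$ is smooth in $(t,X)$ and
holomorphic near $\lambda=\infty$, so that
$$\Psi=e^{\lambda x+\lambda^2y-4\lambda^3t}(1+\xi\lambda^{-1}+\cdots)$$
with real coefficients. Put $u=-2\xi_x$ and
$$L_1=\pd_y-\pd_x^2-u,\qquad L_2=\pd_t+4\pd_x^3+6u\pd_x+3u_x+3w .$$
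Then $e^{-\Phi}L_1\Psi=O(\lambda^{-1})$. Also $e^{-\Phi}L_2\Psi$ is bounded, and it is
$O(\lambda^{-1})$ for a unique real function $w$. Both $L_1\Psi$ and $L_2\Psi$
satisfy $\db f=S\bar f$ and $\mathrm{BC}(Z)$, so they vanish by
Lemma~\ref{lem:sim}. Thus $u=u_S$ and $w=w_S$; in particular $u_S=q$ for $S=0$.
The commutator is
$$[L_1,L_2]=6(u_y-w_x)\pd_x+u_t+u_{xxx}+6uu_x+3w_y+3(u_y-w_x)_x .$$
It annihilates $\Psi$ for all large $\lambda$, which gives \eqref{system}.

For general $S$, replace $S$ by $S\mathbf 1_{|\lambda|\le R}$. By \eqref{Tbound}, the
corresponding operators and their derivatives $D$ converge in norm as
$R\to\infty$, uniformly in $(t,X)$. Hence \eqref{system} passes to the limit.

Next, $r=m-m_0$ satisfies $r=Tm_0+Tr$. We differentiate this equation and use
\eqref{DT} and the identity $(I-T)^{-1}=I+(I-T)^{-1}T$. By induction on the order
of $D$, at each point $(t,X)$,
\begin{equation}\label{Dr}
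|Dr(\lambda)|\le|D(Tm_0)(\lambda)|+C\sum_{D'\le D}\|D'(Tm_0)\|_{L^4(\nu)} .
\end{equation}
Here $C=C(M)$ if $D=\pd_X^\gamma$ with $|\gamma|\le3$. By \eqref{defu}, $u_S$ and
$\nabla u_S$ are fixed smooth functions of $\pd_X^\gamma m(0)$, $|\gamma|\le3$, and
these quantities range over a compact set on which $m(0)>0$. Therefore
\begin{equation}\label{uq}
|u_S-q|+|\nabla(u_S-q)|\le C(M)\sum_{|\gamma|\le3}|\pd_X^\gamma r(0)| .
\end{equation}
A similar bound holds for $w_S-w_q$, with $|\pd_tr(0)|$ added and a constant that
depends on $S$. This proves \eqref{invinf}.

Finally, we expand the $\vt$-dependence of the integrands in $D(Tm_0)(\lambda)$ in
a Fourier series. By \eqref{szego}, $D(Tm_0)(\lambda)$ is then a sum over
$n\in\mathbb Z^g$ of terms
$$e^{2in\cdot\vt(t,X)}\int_\cD F_n(\mu)e^{\pm ik(\mu)\cdot X}\,dA(\mu),\qquad
|F_n|\le C\la n\ra^{-g-1}\la k\ra^{-3}|\lambda-\mu|^{-1}.$$
Here $F_n$ is independent of $X$, and $C\lesssim\|S\|_6$ if $D=\pd_X^\gamma$ with
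$|\gamma|\le3$. We take $k$ as the variable of integration. By the
Hausdorff--Young inequality, the $L^4(\R^2)$ norm of such a term is at most a
constant times $(\int|F_n|^{4/3}J^{-1/3}dA)^{3/4}$. Thus \eqref{int1} gives
$\sup_{t,\lambda}\|D(Tm_0)\|_{L^4(\R^2)}\lesssim C$. The two $L^4$ assertions now
follow from \eqref{Dr}, \eqref{uq} and Fubini's theorem.
\end{proof}

\section{Estimates for the Green function}\label{sec:green}
In this section and the next we take $t=0$ and omit it from the notation. Let
$$m_0^*(X;\lambda)=m_0(\lambda;-\vt(X)),\qquad \Psi_0^*=e^{-\Phi}m_0^* .$$
The function $\Psi_0^*$ satisfies $\mathrm{BC}(-Z)$. Hence the differential
$\Psi_0(X;\mu)\Psi_0^*(X';\mu)\,d\mu$ is real along $\pd\cD$. It follows that
$$P_\lambda(X,X')=\frac1\pi\im\int_0^\lambda\Psi_0(X;\mu)\Psi_0^*(X';\mu)\,d\mu$$
is a single-valued smooth function of $\lambda\in\oD$, constant on each component
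of $\pd\cD$. As a function of $X$ it solves $(\pd_y-\pd_x^2-q)P_\lambda=0$. We write
$X-X'=(x_1,y_1)$.

\begin{lemma}\label{lem:heat}
For $y_1>0$, the limit $H=\lim_{\beta\to\infty}P_{i\beta}$ is the heat kernel of
$\pd_y-\pd_x^2-q$. In particular,
$0\le H\le(4\pi y_1)^{-1/2}\exp(y_1\|q\|_{L^\infty}-x_1^2/4y_1)$.
\end{lemma}
\begin{proof}
Let $R_0\ge1$ be large. By Cauchy's theorem and reflection, for every real $a$ with
$|a|\ge R_0$,
$$H=\frac1{2\pi i}\int_{\re\mu=a}\Psi_0(X;\mu)\Psi_0^*(X';\mu)\,d\mu .$$
Thus $H$ solves the equation in $X$. Choosing $ax_1\le0$, we see that $H$ is
bounded in $x$, locally uniformly in $y_1>0$.

For $y_1\le1$ the integrand is
$e^{\mu x_1+\mu^2y_1}\bigl(1+O(|\mu|^{-1}e^{|x_1|})\bigr)$. The leading term gives the
Gauss kernel. Taking $|a|=R_0+y_1^{-1/2}$ and $ax_1\le0$, we find that the
remainder contributes $O(e^{-|x_1|/\sqrt{y_1}})$. This tends to $0$ in $L^1(\R_x)$
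as $y_1\downarrow0$. The lemma follows from the uniqueness of bounded solutions and
the maximum principle.
\end{proof}

For $\lambda\in\oD$ we define
$$G_\lambda=H\mathbf 1_{y>y'}-P_\lambda,\qquad
\wG_\lambda(X,X')=e^{-\Phi(X-X';\lambda)}G_\lambda(X,X').$$
The kernel $G_\lambda$ is a real fundamental solution of $\pd_y-\pd_x^2-q$. It is
constant in $\lambda$ on each component of $\pd\cD$, and
\begin{equation}\label{dG}
\pd_\lambda G_\lambda=-\frac1{2\pi i}\Psi_0(X)\Psi_0^*(X'),\qquad
\db G_\lambda=\frac1{2\pi i}\overline{\Psi_0(X)}\ \overline{\Psi_0^*(X')} .
\end{equation}

\begin{lemma}\label{lem:green}
For $\lambda\in\oD$ and every multi-index $\gamma$,
\begin{gather}
|(\pd_X+\pd_{X'})^\gamma\wG_\lambda(X,X')|\lesssim1+|y_1|^{-1/2},\label{G1}\\
\sup_X\int\bigl(|\wG_\lambda(X,X')|+|\wG_\lambda(X',X)|\bigr)|f(X')|\,dX'
\lesssim\la\lambda\ra^{-1/6}\|f\|_{W^{1,1}} .\label{G2}
\end{gather}
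If $|\lambda|\le R$, then
\begin{equation}\label{G3}
\sup_X\int\bigl(|\wG_\lambda(X,X')|^2+|\wG_\lambda(X',X)|^2\bigr)|f(X')|\,dX'
\le C(R)\|f\|_{W^{2,1}} .
\end{equation}
\end{lemma}
\begin{proof}
Let $p_1(\lambda)=a+i\eta_1$. By continuity we may assume that $\lambda\in\cD$ and
that the ray $\{a+i\eta:\eta>0\}$ misses the end points of the slits. As the path
of integration we take the preimage of this ray, completed by arcs of $\pd\cD$.
The arcs contribute nothing. With $\mu=p_1^{-1}(a+i\eta)$ we obtain
\begin{equation}\label{Gray}
G_\lambda=\pm\frac1\pi\im\int_Ie^{(a+i\eta)x_1+E(a+i\eta)y_1}A(\eta)\,i\,d\eta,\qquad
A=\frac{m_0(X;\mu)m_0^*(X';\mu)}{p_1'(\mu)},
\end{equation}
where $I=(\eta_1,\infty)$ if $y_1>0$ and $I=(0,\eta_1)$ if $y_1<0$. Let
$d(\eta)=|\re E(a+i\eta)-\re E(a+i\eta_1)|$. The operator $\pd_X+\pd_{X'}$ acts only
on $A$. So the monotonicity in Lemma~\ref{lem:geom} gives
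\begin{equation}\label{Gabs}
|(\pd_X+\pd_{X'})^\gamma\wG_\lambda|\lesssim\int_Ie^{-d(\eta)|y_1|}\,\frac{d\eta}{|p_1'(\mu)|}.
\end{equation}

Fix $R_0$ large. On the part $|a+i\eta|\le R_0$ of the ray, the integral of
$1/|p_1'|$ is bounded uniformly in $a$. Indeed, the zeros of $p_1'$ are simple and
produce only inverse square root singularities. On the rest of the ray,
$|p_1'|\simeq1$ and $\im E'\ge\eta$. Hence between two of its points $\eta,\eta'$
the function $\re E$ changes by at least
$\frac12|\eta^2-\eta'^2|\ge\frac12|\eta-\eta'|^2$. This proves \eqref{G1}.

We have
\begin{equation}\label{trace}
\sup_y\int|f|\,dx+\int\sup_y|f|\,dx\lesssim\|f\|_{W^{1,1}} .
\end{equation}
So \eqref{G1} implies \eqref{G2} for bounded $\lambda$. For large $\lambda$, either
$\eta_1\gtrsim|\lambda|$ or $|a|\gtrsim|\lambda|$.

In the first case, $d(\eta)\gtrsim\eta_1^2$ on the part $|a+i\eta|\le R_0$, and
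$d(\eta)\ge\frac12|\eta^2-\eta_1^2|$ on the rest. Thus \eqref{Gabs} yields
$$|\wG_\lambda|\lesssim\min\{|y_1|^{-1/2},(\eta_1|y_1|)^{-1}\}\le\eta_1^{-1/2}|y_1|^{-3/4},$$
and \eqref{G2} follows from \eqref{trace}.

In the second case the whole ray lies outside the disc of radius $R_0$, so that
$|\wG_\lambda|\lesssim|y_1|^{-1/2}$. The functions $A$ and
$\im E(a+i\eta)-2a\eta$ have uniformly bounded variation in $\eta$, and
$e^{-d(\eta)|y_1|}$ is monotone on $I$. One integration by parts in \eqref{Gray}
gives
$$|\wG_\lambda|\lesssim(1+|y_1|)\,|x_1+2ay_1|^{-1}.$$
Let $K=|a|^{1/3}$. The region where $|y_1|\notin[K^{-1},K]$ contributes
$O(K^{-1/2})\|f\|_{W^{1,1}}$ to \eqref{G2}. In the remaining region, the part where
$|x_1+2ay_1|\ge K^2$ contributes $O(K^{-1})\|f\|_{L^1}$. On the other part
$|\wG_\lambda|\lesssim K^{1/2}$, and for fixed $x_1$ the variable $y_1$ lies in an
interval of length $K^2/|a|$. By \eqref{trace}, this part contributes
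$O(K^{5/2}/|a|)\|f\|_{W^{1,1}}$. This proves \eqref{G2}.

Now let $|\lambda|\le R$. For $|y_1|\ge1$ the kernel $\wG_\lambda$ is bounded, by
\eqref{G1}. For $|y_1|\le1$, integration along the same path shows that
$|e^{-\Phi(X-X';\lambda)}P_\lambda|\le C(R)$. By Lemma~\ref{lem:heat},
$|e^{-\Phi(X-X';\lambda)}H|$ is bounded on $0<y_1\le1$ by a square integrable
function of $X-X'$. Since $\|f\|_{L^\infty}\le\|f\|_{W^{2,1}}$, we obtain
\eqref{G3}.
\end{proof}

\section{The direct problem for large potentials}\label{sec:direct}
Throughout this section, $v\in C_c^\infty(\R^2)$ is real and
$\|v\|_{W^{7,1}}\le M$. We put
$$B_\lambda f(X)=\int\wG_\lambda(X,X')v(X')f(X')\,dX' .$$
The goal is the following bound, which requires no smallness.

\begin{proposition}\label{prop:noexc}
For every $\lambda\in\oD$ the operator $I-B_\lambda$ is invertible on
$L^\infty(\R^2)$, and the norm of its inverse is at most $C(M)$.
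\end{proposition}

We first draw the consequences of such a bound, because they are also needed in
its proof.

\begin{lemma}\label{lem:jost}
Suppose that $\|(I-B_\lambda)^{-1}\|_{L^\infty\to L^\infty}\le\Lambda$ for all
$\lambda\in\oD$. Put $m=(I-B_\lambda)^{-1}m_0$, $\Psi=e^\Phi m$, and
\begin{equation}\label{defS}
S(\lambda)=\frac1{2\pi i}\int v(X)\,\overline{m_0^*(X;\lambda)}\,m(X;\lambda)\,
e^{ik(\lambda)\cdot X}\,dX .
\end{equation}
Then
\begin{equation}\label{Sbound}
\sup_{X,\lambda}|m|\le C(\Lambda),\qquad \|S\|_6\le C(\Lambda,M)\|v\|_{W^{7,1}} .
\end{equation}
For each $X$, the function $m(X;\cdot)$ is the solution of \eqref{dbar} with
$b=Se^{-ik\cdot X}$ and $\vt=\vt(X)$. If $v\in\pd_xC_c^\infty$, then $S$ is rapidly
decreasing and $u_S(0)=q(0)+v$.
\end{lemma}
\begin{proof}
We have $\Psi=\Psi_0+G_\lambda v\Psi$. Hence $(\pd_y-\pd_x^2-q-v)\Psi=0$, and $\Psi$
is smooth in $X$. Differentiating $m=m_0+B_\lambda m$ gives
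$$(I-B_\lambda)\pd^\gamma m=\pd^\gamma m_0+
\sum_{\substack{\gamma_1+\gamma_2+\gamma_3=\gamma\\ \gamma_3\ne\gamma}}
c_{\gamma_1\gamma_2\gamma_3}\int\bigl[(\pd_X+\pd_{X'})^{\gamma_1}\wG_\lambda\bigr]\,
\pd^{\gamma_2}v\ \pd^{\gamma_3}m\,dX' .$$
By \eqref{G1}, \eqref{trace} and induction, every $\pd^\gamma m$ is bounded
uniformly in $(X,\lambda)$. For $|\gamma|\le6$ the bound depends only on $\Lambda$
and $M$. Integration by parts in \eqref{defS} now gives \eqref{Sbound}.

On the compact set $\supp v$, the operator $G_\lambda v$ is real and depends
smoothly on $\lambda\in\oD$. Since it is real, $\Psi$ inherits $\mathrm{BC}(Z)$
from $\Psi_0$. By \eqref{dG},
$$\db\Psi=S\,\overline{\Psi_0}+G_\lambda v\,\db\Psi,$$
and hence $\db\Psi=S\bar\Psi$. By \eqref{G2} and \eqref{szego}, $m\to1$ as
$\lambda\to\infty$. Thus $m(X;\cdot)$ solves \eqref{dbar}.

Finally, let $v=\pd_xv_1$ with $v_1\in C_c^\infty$. The equation for $\Psi$ reads
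$$2p_1m_x=m_y-m_{xx}+(p_2-p_1^2-q-v)m,$$
and $p_2-p_1^2$ is bounded. So $m_x$ and all its $X$-derivatives are
$O(\la\lambda\ra^{-1})$. The same holds for $\pd_xm_0^*$, by \eqref{szego}. In
\eqref{defS} we move the derivative off $v_1$ and then integrate by parts $n$
more times. This gives
$$|S|\le C(n,v)\bigl(|\im p_1|+\la\lambda\ra^{-1}\bigr)\la k\ra^{-n}\quad\text{for every $n$.}$$
By \eqref{ksize}, $S$ is rapidly decreasing. The identity $u_S(0)=q(0)+v$ follows
from \eqref{defu} and the equation for $\Psi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:noexc}]
Let $\cH=L^2(\R^2;|v|\,dX)$. By \eqref{G2} and Schur's test there is an $R=R(M)$
such that $B_\lambda$ has norm at most $\frac12$ on both $L^\infty$ and $\cH$ when
$|\lambda|\ge R$. We take $R$ so large that all the discs $D_j$ lie in
$\{|\lambda|<R\}$.

For $|\lambda|\le R$, estimate \eqref{G3} shows that $B_\lambda$ is a
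Hilbert--Schmidt operator on $\cH$ and that it maps $\cH$ into $L^\infty$. Both
norms are at most $C(M)$, and $B_\lambda$ is continuous in $\lambda$ in the
Hilbert--Schmidt norm. Since $(I-B_\lambda)^{-1}=I+B_\lambda(I-B_\lambda)^{-1}$, it
suffices to bound the inverse on $\cH$ for $|\lambda|\le R$.

Let $s_0>0$ be the supremum of those $s\le1$ for which $I-s'B_\lambda$ is invertible
on $\cH$ for all $s'\in[0,s]$ and all $\lambda\in\oD$. Fix $s\in[0,s_0)$. By
compactness, the inverses of $I-sB_\lambda$ are bounded in $\lambda$, so
Lemma~\ref{lem:jost} applies to the potential $sv$. Let $\Psi$ and $S$ correspond
to this potential. Let $\Psi^*$ solve the transposed equation
$$\Psi^*(X)=\Psi_0^*(X)+s\int\Psi^*(X')v(X')G_\lambda(X',X)\,dX' .$$
As in Lemma~\ref{lem:jost}, $\Psi^*$ satisfies $\mathrm{BC}(-Z)$, and
$e^\Phi\Psi^*\to1$ as $\lambda\to\infty$. Moreover \eqref{dG} gives
$\db\Psi^*=-\bar S\,\overline{\Psi^*}$. We fix $X$ and apply Lemma~\ref{lem:sim} to
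$e^{-\Phi}\Psi$ and to $e^\Phi\Psi^*$. This yields
\begin{equation}\label{product}
\Psi(X;\lambda)\Psi^*(X;\lambda)=e^{\sigma(\lambda)}m_0(\lambda;\vt')\,m_0(\lambda;\vt'')
\end{equation}
for some $\sigma\in\cC$ and $\vt',\vt''\in\R^g$.

Put $V_\lambda=sv(I-sG_\lambda v)^{-1}$, and define
\begin{align*}
Q_s(X;\lambda)&=(G_\lambda V_\lambda G_\lambda)(X,X)
=s\int\wG_\lambda(X,X')v(X')\bigl[(I-sB_\lambda)^{-1}\wG_\lambda(\cdot,X)\bigr](X')\,dX',\\
\rho(\lambda)&=P_\lambda(X,X)-Q_s(X;\lambda).
\end{align*}
The integral converges by \eqref{G3}. The function $\rho$ is real, smooth on
$\oD$, and constant on each component of $\pd\cD$. We have
$$\pd_\lambda V_\lambda=V_\lambda(\pd_\lambda G_\lambda)V_\lambda,\qquad
\Psi=\Psi_0+G_\lambda V_\lambda\Psi_0,\qquad \Psi^*=\Psi_0^*+\Psi_0^*V_\lambda G_\lambda .$$
Therefore \eqref{dG} gives
\begin{equation}\label{drho}
\pd_\lambda\rho=\frac1{2\pi i}\Psi(X;\lambda)\Psi^*(X;\lambda).
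\end{equation}

By \eqref{product} and \eqref{drho}, $\rho$ has no critical point in $\cD$. On
each $C_j$, the product \eqref{product} vanishes at some point $\lambda_j$, to an
order $n\in\{1,2\}$. Integrating \eqref{drho} along rays that enter $\cD$ at
$\lambda_j$, we find a constant $c\ne0$ such that
$$\rho(\lambda)-\rho(\lambda_j)=\re\bigl(c(\lambda-\lambda_j)^{n+1}\bigr)
+o(|\lambda-\lambda_j|^{n+1}).$$
Since $n+1\ge2$, the leading term takes both signs on any open half plane of
directions. So the constant value of $\rho$ on $C_j$ is neither the maximum nor
the minimum of $\rho$ on $\oD\cap\{|\lambda|\le R\}$. Also, $\rho$ is constant on
$\R$. Both extrema are therefore attained on the semicircle $|\lambda|=R$.

On this semicircle $\|(I-sB_\lambda)^{-1}\|_{\cH\to\cH}\le2$, so that
$|Q_s|\le C(M)$ there by \eqref{G3}. Since $|P_\lambda(X,X)|\le C(R)$ for
$|\lambda|\le R$, we conclude that
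\begin{equation}\label{Qbound}
|Q_s(X;\lambda)|\le C(M)\qquad\text{for all $X\in\R^2$, $|\lambda|\le R$ and $s<s_0$.}
\end{equation}

Now consider the regularized determinant $\det_2(I-sB_\lambda)$ on $\cH$. For
$s<s_0$,
$$\frac d{ds}\log{\det}_2(I-sB_\lambda)
=-s\Tr\bigl(B_\lambda(I-sB_\lambda)^{-1}B_\lambda\bigr)
=-\int v(X)Q_s(X;\lambda)\,dX .$$
By \eqref{Qbound} and continuity, $|\det_2(I-sB_\lambda)|\ge e^{-MC(M)}$ for
$|\lambda|\le R$ and $s\le s_0$. Carleman's inequality \cite[Section XI.6]{DS}
states that for a Hilbert--Schmidt operator $B$ with $\det_2(I-B)\neq0$,
$$\|(I-B)^{-1}\|\,|{\det}_2(I-B)|\le\exp\bigl(\tfrac12+\tfrac12\|B\|_{HS}^2\bigr).$$
Thus $I-s_0B_\lambda$ has an inverse of norm at most $C(M)$ for all $\lambda$. Such
a uniform bound implies invertibility for all $s$ near $s_0$. Hence $s_0=1$, and
the proposition is proved.
\end{proof}

\section{The decay estimate}\label{sec:decay}
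By \eqref{invinf}, it remains to estimate an oscillatory integral. We first show
that its phase is never too degenerate. Write $\Phi'=\pd_\mu\Phi(t,X;\mu)$ and
$\varrho=|(t,X)|$.

\begin{lemma}\label{lem:phase}
Let $\varrho>0$ and $0<r\le1$. The function $\Phi'$ has at most $2g+2$ zeros in
$\oD$. If $\mu\in\cD$ is at distance at least $r$ from them, then
$|\Phi'(\mu)|\gtrsim\varrho\,r^3\la\mu\ra^{-6}$.
\end{lemma}
\begin{proof}
We regard $\varrho^{-1}d\Phi$ as a nonzero holomorphic section of the bundle of
differentials with a pole of order at most $4$ at $\infty$. This bundle has degree
$2g+2$. By \eqref{twozeros}, every zero of the section has multiplicity at most
$3$.

The sections $\varrho^{-1}d\Phi$ form a compact family. Fix smooth metrics on
$\Gamma$ and on the bundle, the former invariant under conjugation. By the
Weierstrass preparation theorem and compactness, the norm of the section is
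bounded below by a constant times the cube of the distance to its zero set. That
set is symmetric under conjugation, so the distance from $\mu$ to it is
$\gtrsim r\la\mu\ra^{-2}$. On $\oD$ the norm is comparable to
$\varrho^{-1}|\Phi'|\la\mu\ra^{-2}$, and the lemma follows.
\end{proof}

The function $S$ is not controlled in any H\"older norm by $\|v\|_{W^{7,1}}$. To
get around this we insert the formula \eqref{defS} into the integral, and use the
fact that $\db m$ is bounded.

\begin{lemma}\label{lem:decay}
Let $v\in\pd_xC_c^\infty(\R^2)$ be real with $\|v\|_{W^{7,1}}\le M$, and let $S$ be
given by \eqref{defS}. Then for $|\gamma|\le3$ and all $t$, $X$, $\lambda$,
$$|\pd_X^\gamma(Tm_0)(t,X;\lambda)|\le C(M)\la t\ra^{-1/185}\|v\|_{W^{7,1}} .$$
\end{lemma}
\begin{proof}
In this proof the constants may depend on $M$. For bounded $t$ the estimate
follows from \eqref{Tbound} and \eqref{Sbound}, so let $|t|$ be large. By
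\eqref{defT}, it suffices to estimate the integrals
$$\int_\cD F(\mu)S(\mu)e^{-2i\im\Phi(t,X;\mu)}\,dA(\mu),\qquad
F=\pd_\vt^\kappa\cK(\lambda',\mu;\vt)\ \overline{\pd_\vt^{\kappa'}m_0(\mu;\vt)}\ k(\mu)^{\gamma'},$$
where $\lambda'\in\{\lambda,\bar\lambda\}$ and $|\kappa|+|\kappa'|+|\gamma'|\le3$.

For small $\eps>0$ let
$$U_\eps=\{\mu\in\cD:\ |\mu|\le\eps^{-1},\ \dist(\mu,\pd\cD\cup\{\lambda\})\ge\eps\}.$$
Choose a smooth function $0\le\chi_1\le1$ which equals $1$ on $U_\eps$, is
supported in $U_{\eps/2}$, and satisfies $|\nabla\chi_1|\lesssim\eps^{-1}$. By
\eqref{ksize} and Lemma~\ref{lem:geom},
$d\nu\lesssim\beta(1+\beta\la\alpha\ra)^{-3}d\alpha\,d\beta$, and hence
$\nu(\cD\setminus U_\eps)\lesssim\eps$. By \eqref{int2} and \eqref{Sbound}, the part
of the integral with the factor $1-\chi_1$ is $O(\eps^{1/4}\|v\|_{W^{7,1}})$.

By \eqref{defS}, the part with the factor $\chi_1$ equals
$$\frac1{2\pi i}\int v(X')\left(\int_\cD A(\mu)e^{\bar\Phi-\Phi}\,dA(\mu)\right)dX',\qquad
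A=\chi_1F\,\overline{m_0^*(X';\mu)}\,m(X';\mu).$$
Here $m$ and $m_0^*$ are taken at time $0$, and now $\Phi=\Phi(t,X-X';\mu)$, so that
$\varrho=|(t,X-X')|\ge|t|$. On $\supp\chi_1$ we have $|k|\lesssim\eps^{-2}$, and the
factor $\pd_\vt^\kappa\cK$ is holomorphic in $\mu$ and $O(\eps^{-1})$. The functions
$m$ and $\db m=b\bar m$ are bounded, by Lemma~\ref{lem:jost} and
Proposition~\ref{prop:noexc}. Therefore
$$|A|\lesssim\eps^{-7},\qquad|\db A|\lesssim\eps^{-8}.$$

Choose a smooth function $0\le\chi_2\le1$ which vanishes within distance $\eps^4$
of the zeros of $\Phi'$ in $\oD$, equals $1$ at distance at least $2\eps^4$ from
them, and satisfies $|\nabla\chi_2|\lesssim\eps^{-4}$. The part of the inner
integral with the factor $1-\chi_2$ is $O(\eps^{-7}\eps^8)$. On
$\supp(\chi_1\chi_2)$ we have $|\Phi''|\lesssim\varrho\eps^{-1}$, and
$|\Phi'|\gtrsim\varrho\eps^{18}$ by Lemma~\ref{lem:phase}. This set has area
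$O(\eps^{-2})$. Since $\db e^{\bar\Phi-\Phi}=\overline{\Phi'}e^{\bar\Phi-\Phi}$,
$$\left|\int\chi_2Ae^{\bar\Phi-\Phi}\,dA\right|
\le\int\left|\db\left(\frac{\chi_2A}{\overline{\Phi'}}\right)\right|dA
\lesssim|t|^{-1}\eps^{-46}.$$
Altogether we obtain the bound $(\eps^{1/4}+|t|^{-1}\eps^{-46})\|v\|_{W^{7,1}}$. It
remains to take $\eps=|t|^{-4/185}$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
We have not shown that $u_S-q$ is square integrable, so \eqref{en2} does not
identify $u_S$ with the solution of the Cauchy problem. The following uniqueness
result in $L^4$ does.

\begin{lemma}\label{lem:unique}
Let $(u,w)$ and $(\tilde u,\tilde w)$ solve \eqref{system} on $I\times\R^2$, where
$I\ni0$ is a compact interval. Assume that these functions and all their
$X$-derivatives are bounded and continuous. Put $d=u-\tilde u$ and $e=w-\tilde w$.
If $d(0)=0$ and $d_x,e\in L^\infty(I;L^4(\R^2))$, then $d=0$.
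\end{lemma}
\begin{proof}
With $a=u+\tilde u$ we have
$$d_t+d_{xxx}+3(ad)_x+3e_y=0,\qquad e_x=d_y .$$
For $R\ge1$ let $\phi=\la(x/R,\,y/\sqrt R)\ra^{-3}$. Integration by parts gives
$$\frac d{dt}\int\phi d^2\,dX=\int\Bigl\{(\phi_{xxx}+3a\phi_x-3a_x\phi)d^2
-3\phi_x(d_x^2+e^2)+6\phi_yde\Bigr\}\,dX .$$
We have $|\phi_x|+|\phi_{xxx}|\lesssim\phi/R$, $|\phi_y|\lesssim\phi/\sqrt R$ and
$\|\phi\|_{L^2}\simeq R^{3/4}$. Hence, with $C$ independent of $R$,
$$\left|\frac d{dt}\int\phi d^2\,dX\right|\le C\int\phi d^2\,dX
+CR^{-1/4}\bigl(\|d_x\|_{L^4}^2+\|e\|_{L^4}^2\bigr).$$
We apply Gronwall's inequality and let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Uniqueness follows from \eqref{en2}. Suppose first that $v_0=\pd_xv_1$ with
$v_1\in C_c^\infty(\R^2)$. By Proposition~\ref{prop:noexc} and
Lemma~\ref{lem:jost}, the function $S$ associated with $v_0$ is rapidly
decreasing, and
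$$\|S\|_6\le C(M)\|v_0\|_{W^{7,1}},\qquad u_S(0)=q(0)+v_0 .$$
By Proposition~\ref{prop:inverse} and Lemma~\ref{lem:decay}, $u_S$ satisfies
\eqref{main1} and \eqref{main2} with $\delta=1/185$.

Let $v$ be the maximal $H^\infty$ solution of \eqref{duhamel}, and put
$$\tilde w(t)=e^{t\mL}\pd_yv_1-3\int_0^te^{(t-s)\mL}\pd_y(2qv+v^2)(s)\,ds .$$
Then $\tilde w$ is continuous with values in $H^\infty$, and $\tilde w_x=v_y$. Hence
$(q+v,\,w_q+\tilde w)$ solves \eqref{system}. By Proposition~\ref{prop:inverse},
Lemma~\ref{lem:unique} applies to this pair and $(u_S,w_S)$ on every compact
interval of existence. Thus $q+v=u_S$. In particular $\|\nabla v\|_{L^\infty}$ is
bounded, so $v$ is global. This proves the theorem for $v_0\in\pd_xC_c^\infty$, with
a constant that depends only on $\cD$ and $M$.

Now let $v_0\in W^{7,1}(\R^2)$ be real and nonzero. Take real $f_n\in C_c^\infty$
with $f_n\to v_0$ in $W^{7,1}$, and put
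$$v_0^n(x,y)=f_n(x,y)-\frac1{\ell_n}\int_0^{\ell_n}f_n(x-a,y)\,da .$$
By Plancherel's theorem we can choose $\ell_n$ so large that the last term has
$L^2$ norm at most $1/n$. Then $v_0^n\in\pd_xC_c^\infty$, and
$\|v_0^n\|_{W^{7,1}}\le3\|v_0\|_{W^{7,1}}$ for large $n$. Since
$W^{7,1}(\R^2)\subset H^6(\R^2)$, the sequence $v_0^n$ is bounded in $H^6$ and
converges to $v_0$ in $L^2$.

The corresponding solutions $v^n$ are global and satisfy \eqref{main1} and
\eqref{main2} uniformly in $n$. Let $I\ni0$ be a compact interval. By \eqref{en1}
they are bounded in $C(I;H^6)$, and by \eqref{en2} they form a Cauchy sequence in
$C(I;L^2)$. Hence they converge in $C(I;H^3)$ to a solution $v$ of
\eqref{duhamel}. Since $H^3(\R^2)\subset W^{1,4}\cap W^{1,\infty}$, the estimates
\eqref{main1} and \eqref{main2} pass to the limit.
\end{proof}

\end{document}
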